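# General Fano complete intersections of index one are birationally superrigid

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a Zariski general Fano complete intersection of index one and dimension at least four in complex projective space is birationally superrigid. There is no restriction on the degrees or the codimension, and the bound on the dimension is sharp.

## 1. Introduction

Let $X\subset\mathbb P^{n+r}$ be a smooth complete intersection of type $(d_1,\dots,d_r)$, where $2\le d_1\le\dots\le d_r$ and $\sum(d_i-1)=n$. Then $\dim X=n$ and $-K_X=H$ is the hyperplane class. We write $2^k$ for $k$ entries equal to $2$. The variety $X$ is *birationally superrigid* if every birational map from $X$ to a Mori fibre space is an isomorphism.

**Previous results.** Every smooth $X$ is superrigid if $r=1$ and $n\ge3$ (Iskovskikh–Manin [IM], completed by de Fernex [dF]), or if $n\ge10r$ (Zhuang [Zh]). Cheltsov [Ch] treated fourfolds of type $(2,4)$ without planes. Pukhlikov proved superrigidity of the general $X$ in the following cases:

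- $n\ge 2r+1$ and $n\ge4$ [P1];
- $n\ge\max(7,r+3)$ and $d_r\ge4$ [P2];
- intersections of quadrics and at least two cubics with $n\ge12$, and five such families with $n=10,11$ [P3].

This left open the three infinite series $(2,\dots,2)$, $(2,\dots,2,3)$, $(2,\dots,2,4)$, and further families with $n\le11$; see [P3, §0.1] and [EP]. We settle all the remaining cases.

**Theorem.** *For every type with $n\ge4$, a Zariski general $X$ is birationally superrigid. In particular, it is not rational, and $\operatorname{Bir}X=\operatorname{Aut}X$.*

This proves the assertion about general members in [P2, Conjecture 1] for ordinary projective space. It fails for $n=3$: type $(2,3)$ has non-regular birational involutions, and type $(2,2,2)$ is birational to a conic bundle. We make no claim about arbitrary smooth members.

**Method.** Pukhlikov's hypertangent divisors give sufficient multiplicity bounds except at points lying on lines. As in [P3], we estimate the error caused by the lines. We overcome this error with three further tools:

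- an auxiliary divisor obtained from Nadel vanishing (§5), inspired by the use of multiplier ideals in [dF, Zh];
- a test class, in the sense of [IM], built from hypertangent divisors at a point moving along a line (§6);
- two local inequalities (Lemmas 7.1 and 8.1), the second refining the $8n^2$-inequality of [Ch, P6].

## 2. Conventions and quoted results

By [dF] and [P1] we may assume that $r\ge3$ or $(n,r)=(4,2)$. Put
$$d=\prod d_i,\qquad \omega=\prod d_i!\ \ge 2^n .$$

For a linear system $\mathcal M$ without fixed components, we call $M=\frac1k\mathcal M$ a mobile boundary. Its singularities and multiplier ideals $\mathcal J$ are those of the base ideal with exponent $1/k$. The cycle $M^2$ is $k^{-2}D_1\cdot D_2$ for general $D_i\in\mathcal M$. Log discrepancies are denoted by $A(\cdot)$.

We use the standard vanishing theorems [La, Ch. 9], inversion of adjunction, and the following facts.

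**(A)** (Noether–Fano.) If $(X,M)$ is canonical for every mobile boundary $M\sim_{\mathbb Q}H$, then $X$ is superrigid. It suffices to consider pencils.

**(B)** [Co, Theorem 3.1] Let $C$ be a smooth curve on a smooth surface germ $(S,p)$, and let $a\ge0$. If $(S,(1-a)C+M)$ is not log canonical (lc) at $p$, then $(M^2)_p>4a$.

**(C)** [dFEM, Theorem 1.1] An ideal $\mathfrak a$ of finite colength on a smooth surface germ has colength at least $2/\operatorname{lct}(\mathfrak a)^2$.

**(D)** [P4, Proposition 3.6] If $M\sim_{\mathbb Q}H$ and $B\subset X$ has dimension at least $r$, then $\operatorname{mult}_BM\le1$.

**(E)** Let $B$ be a non-canonical centre of $(X,M)$ of codimension $c$. Then $\operatorname{mult}_BM>1$. By inversion of adjunction, if $x\in B$ is general and $2\le j<c$, the restriction of the pair to a general $j$-dimensional linear section through $x$ is not lc at $x$.

## 3. Finite schemes

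A finite subscheme of $\mathbb P^N$ is *independent* if it imposes independent conditions on linear forms. It is *curvilinear* if its embedding dimension is at most one at every point.

Consider tuples $(q_1,\dots,q_{N+1})$ of forms of fixed degrees $\ge2$ on $\mathbb P^N$. Call a tuple *regular* if any $N$ of its forms have finitely many common zeros. Let $F$ be the union of those connected components of the scheme $\{q_1=\dots=q_N=0\}$ at whose support $q_{N+1}$ vanishes, and let $\ell$ be its length.

Put $g(c)=c$ for $c\le9$ and $g(c)=2g(c-3)$ for $c\ge10$. Then $c\le g(c)\le2^{(c+2)/3}$ for $c\ge7$.

**Lemma 3.1.** *Let $c\le N+1$. Outside a set of tuples of codimension greater than $c$:*

(a) *the tuple is regular;*

(b) *the embedding dimension $\rho$ of $F$ at any point satisfies $\rho^2<c$;*

(c) *if $\rho\le2$ at all points, then $F$ is independent and $\ell\le c$, with $\ell<c$ unless $F$ is curvilinear;*

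(d) *$\ell\le g(c)$.*

The proofs of (a) and (d) use ideas from [P1] and [P5], respectively.

*Proof.* (a) Suppose $N$ of the forms vanish on an irreducible curve spanning $\mathbb P^b$. Starting from $\mathbb P^b$, intersect with the forms in turn, each time retaining a component containing the curve. The dimension drops at most $b-1$ times. So at least $N+1-b$ forms vanish on an irreducible variety that spans $\mathbb P^b$ and is determined, up to finitely many choices, by the earlier forms. Each such vanishing imposes at least $2b+1$ conditions. The codimension is therefore at least
$$(N+1-b)(2b+1)-(b+1)(N-b)=b(N+2-b)+1\ge N+2.$$

(b) A common zero costs one condition, and corank $\rho$ of an $N\times N$ Jacobian costs $\rho^2$ more.

(c) The punctual Hilbert scheme of length $l$ of the plane is irreducible of dimension $l-1$, with dense curvilinear locus [Br]. A punctual scheme of embedding dimension $\le2$ is a graph over a plane scheme. Hence locally planar subschemes of $\mathbb P^b$ with length $l$ and $s$ points of support depend on at most $(b-1)l+s$ parameters. The non-curvilinear ones depend on fewer.

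If such a scheme imposes independent conditions on quadrics, then requiring it to lie in $F$ imposes $Nl+s$ conditions.

A minimal dependent scheme spans a $\mathbb P^b$ with $l=b+2$. It imposes independent conditions on quadrics, because its Hilbert function increases strictly until it reaches $l$. It depends on at most
$$(b+1)(N-b)+(b-1)(b+2)+s=Nl+s-(N+2)$$
parameters. So $F$ is independent outside codimension $N+2$. The same count with $b=N$ shows that an independent $F$ of length $l$ occurs in codimension at least $l$, and at least $l+1$ if it is not curvilinear.

(d) For $c\le9$ use (b) and (c). For $c\ge10$ we use induction on $N$. Suppose the closure of the set of regular tuples with $\ell>g(c)$ has a component $\Sigma$ of codimension at most $c$. By (c), a general member has a point $p\in F$ with $\rho\ge3$. Renumber the first $N$ forms so that $dq_N(p)$ lies in the span of $dq_1(p),\dots,dq_{N-1}(p)$.

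Let $q'$ be the tuple with $q_N$ omitted, and let $\Phi$ be the component through $q_N$ of the fibre of $\Sigma$ over $q'$. The tuples $q'$ vary in codimension $c'$, and $\Phi$ is a cone of codimension $c''$, where $c'+c''\le c$. Since $q'$ has finitely many zeros, we can take $p$ constant on $\Phi$. Thus $\Phi$ lies in the linear space $\Xi$ of forms that vanish at $p$ and have differential in the above span. This space has codimension $\rho+1\ge4$, so $c''\ge4$.

Call a nonzero linear form $l$ *good* if $q'|_{l=0}$ is regular with $\ell\le g(c-3)$. By induction and the generality of $q'$, the other linear forms lie in codimension greater than $c-3-c'\ge c''-3\ge1$. Choose a good $l_1$ vanishing at $p$, and a general form $h$ of degree $\deg q_N-2$.

We have $hl_1l_2\in\Xi$ whenever $l_2(p)=0$. So the linear forms $l_2$ with $hl_1l_2\in\Phi$ contain a cone of codimension at most $1+(c''-4)$, and one of them is good. Replacing $q_N$ by $hl_1l_2$ gives a member of $\Sigma$ whose first $N$ forms have finitely many zeros, and for which $\ell\le2g(c-3)$. This contradicts upper semicontinuity of $\ell$. ∎

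For a finite scheme $F$ and an effective $k$-cycle $K$, with $k\ge1$, let $e(F;K)$ be the sum of the Hilbert–Samuel multiplicities of the ideal of $F$ on $K$. At each point, this multiplicity is the least intersection number of $K$ with $k$ elements of the ideal. The minimum is attained by general linear combinations of generators.

**Lemma 3.2.**

(a) *If $F$ is a local complete intersection of length $\ell$, supported at $p$, with embedding dimension at most $k$, then $e(F;K)\le\ell\operatorname{mult}_pK$.*

(b) *If $F$ is independent and curvilinear, then $e(F;K)\le(k+1)\deg K$.*

(c) *If $F$ is independent and $k=1$, then $e(F;K)\le2\deg K$.*

*Proof.* We may assume that $K$ is irreducible.

(a) For general coordinates, $R=\mathbb C[[z_1,\dots,z_k]]$ surjects onto $\mathcal O_F$, and $\widehat{\mathcal O}_{K,p}$ is finite of rank $\operatorname{mult}_pK$ over $R$. The kernel $\mathfrak c$ of the surjection is a complete intersection ideal, so $e(\mathfrak c)=\ell$. Hence $e(F;K)\le e(\mathfrak c\widehat{\mathcal O}_{K,p})=\ell\operatorname{mult}_pK$.

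(b) Add general points so that the linear forms are identified with $\mathcal A=H^0(\mathcal O_F)=\prod\mathbb C[s]/(s^{l_i})$. The connected commutative group $\mathcal A^*$ acts on $\mathbb P^N$ and preserves $F$. It has finitely many orbits, and their closures are linear. By Borel's fixed point theorem on the Chow variety, $K$ degenerates under this action to a sum of $\deg K$ linear spaces $\Lambda$. The number $e(F;\cdot)$ cannot decrease in the limit. Finally, $e(F;\Lambda)=\operatorname{length}(F\cap\Lambda)\le k+1$, since $F\cap\Lambda$ is curvilinear and independent.

(c) The ideal of $F$ is $2$-regular, so some quadric contains $F$ but not $K$. ∎

## 4. The general complete intersection

### Hypertangent divisors

Let $x\in X$ have maximal ideal $\mathfrak m$. Let $\widetilde X\to X$ be its blow-up, with exceptional divisor $E=\mathbb P^{n-1}$. In affine coordinates centred at $x$, decompose the equations into homogeneous parts: $f_j=f_{j,1}+\dots+f_{j,d_j}$.

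There are $n$ truncations $f_{j,1}+\dots+f_{j,a}$ with $1\le a<d_j$. Order them lexicographically by $(a,j)$ and call them $g_1,\dots,g_n$, with degrees $a_1\le\dots\le a_n$. Then
$$\prod(a_i+1)=\omega,\qquad\prod a_i=\omega/d.$$
Each $g_i$ defines a section of $L_i=a_iH-(a_i+1)E$ on $\widetilde X$. Up to sign, its restriction $q_i$ to $E$ is the corresponding $f_{j,a+1}|_E$.

Apply §3 to $(q_1,\dots,q_n)$, obtaining $F\subset E$ of length $\ell$. Let $F_0\subset F$ be the scheme $q_1=\dots=q_n=0$. The ideals $(q_1,\dots,q_i)$ do not depend on the affine chart.

For fixed $x$ and fixed linear parts, the forms $q_i$ are arbitrary. So a general $X$ avoids any condition of codimension greater than $n$ on the tuple. By Lemma 3.1 we may assume the following.

**(G1)** At every $x$, the forms $q_1,\dots,q_{n-1}$ have finitely many zeros, $\rho^2<n$, and $\ell\le g(n)$. If $n\le9$, then $F$ is independent, and it is curvilinear when $\ell=n$. The points $x$ with $\ell>3$ lie in codimension at least $4$.

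Let $B_i\subset\widetilde X$ be the zero scheme of the first $i$ sections. On $X$, all the $g_i$ vanish exactly where all the $f_{j,a}$ do. Hence $B_n$ is supported on the strict transforms of the finitely many lines through $x$.

A component of $\{g_1=\dots=g_{n-1}=0\}$ of dimension $\ge2$ would meet $g_n=0$ in such a line, and its tangent cone at $x$ would contradict (G1). By ampleness, for every $i\le n-1$, the scheme $B_i$ has codimension $i$ in $\widetilde X$ and $B_i\cap E$ has codimension $i$ in $E$.

For a line $L\subset X$ through $x$, let $\ell_L$ be the multiplicity of its strict transform in the curve $B_{n-1}$. Intersecting with $E$ gives $\sum\ell_L\le\ell$.

### Further generality conditions

**(G2)** For type $2^n$ with $n\le6$, the scheme $F_0$ is curvilinear.

Indeed, a common zero at which the $n\times(n-1)$ Jacobian has corank two costs $1+6$ conditions.

**(G3)** For type $(2^4,3)$, either $F$ is curvilinear or $\sum\ell_L\le4$.

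We need only consider a non-curvilinear $F$ with $\ell=5$, which occurs in codimension at least $6$. So we may assume that $q_6$ is a general cubic through the support of $F$. We may also assume that $dq_1,\dots,dq_4$ have rank at least $3$ there, since the contrary costs $7$ conditions.

Let $C=\{q_1=\dots=q_4=0\}\subset E$, and let $p\in F$ have $\rho=2$. Then $q_5\in\mathfrak m_{C,p}^2$, so $F$ has length at least $2\operatorname{mult}_pC$ at $p$. In the affine chart, $B_5$ is the divisor $q_5+q_6=0$ on the cone over $C$. The line corresponding to $p$ therefore has $\ell_L=\operatorname{mult}_pC$, and $\sum\ell_L<5$.

**(G4)** Every line $L\subset X$ meets only finitely many lines, and all summands of $T_X|_L$ have degree at least $-1$.

The second assertion holds because the Fano scheme of lines of a general $X$ is smooth of the expected dimension [DM, Théorème 2.1], so that $H^1(N_{L/X})=0$.

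For the first, suppose an irreducible one-parameter family of lines meets $L$, necessarily at a varying point, and spans a $\mathbb P^{k+1}$. General members $L_1,\dots,L_{k+1}$ give a $(k+1)$-dimensional family of configurations on $X$ in which $L,L_1,\dots,L_k$ span $\mathbb P^{k+1}$. We count parameters minus conditions on $X$.

- The line $L$ contributes $n-2$.
- Each $L_i$ with $i\le k$ contributes $(n+r)-\sum d_j=0$.
- The linearly joined union $L\cup L_1\cup\dots\cup L_k$ is cut out by quadrics. So $L_{k+1}$ imposes at least $\sum(d_j-1)=n$ conditions, and contributes at most $k+1-n$.

The total is at most $k-1<k+1$, so this does not occur on a general $X$.

**(G5)** An irreducible subvariety $W$ of codimension two has $\deg W\ge d$. Its degree is divisible by $d$ if $n\ge5$. For $n=4$, this also holds if $W$ is swept out by lines meeting a curve of degree at most $20$.

For $n\ge5$ this is the Lefschetz theorem. For $n=4$, every surface on a very general $X$ has class in $\mathbb ZH^2$, by the Noether–Lefschetz theorem [De] and the indivisibility of $H^2$. Since (G5) concerns only surfaces of bounded degree, it holds on a nonempty Zariski open set.

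In particular, linear sections of codimension two are integral. Hence **no subvariety of codimension two lies in three independent hyperplanes**.

From now on $X$ satisfies (G1)–(G5).

**Proposition 4.1.** *Let $W\ni x$ be irreducible of codimension $j\in\{2,3\}$, with $j\le r$. Let $K=\widetilde W\cdot E$ be its projectivized tangent cone. Then*
$$\operatorname{mult}_xW\le 2^j\,\frac{d_r}{d_r-1}\,\frac{\deg W}{d},\tag{1}$$
$$\operatorname{mult}_xW\le 2^j\Big(\frac{\deg W}{d}+\frac{e(F;K)}{\omega}\Big).\tag{2}$$
*If $j=2$, then also*
$$\operatorname{mult}_xW\le 4\Big(\frac{\deg W}{d}+\frac1\omega\sum_{L\ni x}\ell_L\operatorname{mult}_LW\Big).\tag{3}$$

*Proof.* For $l\le i$, the class $L_i-L_l$ is a nonnegative multiple of the free class $H-E$. So $g_1,\dots,g_i$ generate a subsystem of $|L_i|$ with base scheme $B_i$. For general members $D_i$ of these subsystems,
$$C=\widetilde W\cdot D_{j+1}\cdots D_{n-1}$$
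is an effective $1$-cycle with no component in $E$. The inequality $(H-E)\cdot C\ge0$ is (1).

Let $c_L$ be the coefficient of $\widetilde L$ in $C$. We have $L_n\cdot\widetilde L=-1$, and $L_n$ is nonnegative on all other curves. Therefore
$$\omega\deg W/d-2^{-j}\omega\operatorname{mult}_xW=L_n\cdot C\ge-\sum c_L.$$

Take $n-1-j$ general linear combinations of the local equations of $B_{n-1}$. After reduction to echelon form, they are local equations of admissible divisors $D_{j+1},\dots,D_{n-1}$. Intersecting $C$ with $E$ and using semicontinuity gives $\sum c_L\le e(F;K)$, which proves (2).

The same argument applies on a slice transversal to $L$ at a general point. There $B_{n-1}$ has length $\ell_L$. Its embedding dimension is at most that of $F$, hence at most $n-3$. For $j=2$, Lemma 3.2(a) gives $c_L\le\ell_L\operatorname{mult}_LW$, which proves (3). ∎

Put $\varepsilon=n-1$ for $n\le9$, and $\varepsilon=g(n)$ for $n\ge10$. By (G1) and Lemma 3.2,
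$$e(F;K)\le\varepsilon\deg K\quad\text{if }\dim K=n-3,\text{ or if }\dim K=n-4\text{ and }n\ge6.\tag{4}$$

## 5. An auxiliary divisor

Suppose, for a contradiction, that $(X,M)$ is not canonical, where $M\sim_{\mathbb Q}H$ is given by a pencil. Put $Z=M^2$, so $\deg Z=d$.

By (G5), all coefficients of $Z$ are at most $1$. So there is no non-canonical centre of codimension two. Moreover, by (B), the ideal $\mathcal J(\lambda M)$ is trivial at the generic points of $Z$ for every $\lambda<2$.

Put $t=\min(r,n-1)-1$ if $r\ge3$, and $t=0$ if $r=2$.

**Proposition 5.1.** *Let $x\in X$ and let $0<\lambda<2$ be rational. There is a section of $\mathcal J(\lambda M\cdot\mathfrak m^{n+t})\otimes\mathcal O_X(n+1)$ whose divisor $G$ contains no component of $Z$.*

*Proof.* It suffices to find a section that is nonzero at a general point $y$ of a given component of $Z$. The line $\overline{xy}$ is not contained in $X$.

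Let $T$ be the space of linear forms vanishing on the embedded tangent space at $x$. Its base locus in $X$ has codimension at least $\min(r,n-1)$. So if $r\ge3$, then $y$ is not a base point, and the members of $T$ through $y$ have base locus of codimension at least $t$.

Choose general $s_1,\dots,s_t\in T$ vanishing at $y$, and general linear forms $s_{t+1},\dots,s_n$ vanishing at $x$ and $y$. Then $y$ is an isolated common zero of the $s_i$ on $X$.

Let $\mathfrak a_i\subset\mathfrak m^2$ be the base ideal of $T$ for $i\le t$, and let $\mathfrak a_i=\mathfrak m$ for $i>t$. The Koszul complex of the $s_i$ has a subcomplex with terms
$$\mathcal K^{-p}=\bigoplus_{|I|=p}\mathcal J\Big(\lambda M\cdot\prod_{i\notin I}\mathfrak a_i\Big)\otimes\mathcal O_X(n+1-p).$$
Since $K_X=-H$ and $\lambda<2$, Nadel vanishing shows that these terms have no higher cohomology. Hence $H^0(\mathcal K^0)\to\mathbb H^0(\mathcal K^\bullet)$ is surjective.

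Near $y$, the complex is the full Koszul complex, which is exact away from $y$. Thus $y$ is isolated in the support of its cohomology, and $\mathcal O_{X,y}/(s_1,\dots,s_n)$ is a direct summand of $\mathbb H^0(\mathcal K^\bullet)$. So some section of $\mathcal K^0$ is nonzero at $y$. Finally, $\prod\mathfrak a_i\subset\mathfrak m^{n+t}$. ∎

## 6. Centres of codimension three

Let $B$ be a non-canonical centre of codimension three, and let $x\in B$ be general. Put $\mu=\operatorname{mult}_BM$ and $m=\operatorname{mult}_BZ$. Then
$$m>\mu^2+4(2-\mu)=4+(2-\mu)^2.\tag{5}$$
For $\mu>2$ this follows from $m\ge\mu^2$. For $\mu\le2$, blow up $x$ on the surface given by (E), and apply (B) to the exceptional curve, which has coefficient $\mu-1$.

### Case 1: no line through $x$ lies in $B$

Let $W\ni x$ be a component of $Z$. Since $x$ is general in $B$, any component of $\operatorname{Sing}W$ through $x$ equals $B$. Therefore $\operatorname{mult}_LW\le1$ for all lines $L\ni x$. By (G1) we have $\ell\le3$, so (3) gives
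$$\operatorname{mult}_xW\le4\deg W/d+12/\omega<4\deg W/d+1.$$
If $d$ divides $\deg W$, it follows that $\operatorname{mult}_xW\le4\deg W/d$. If $W$ contains no line through $x$, the same bound follows directly from (3).

One of these alternatives always holds. This is clear for $n\ge5$. For $n=4$, the ideal $\mathcal J(\frac32M)$ vanishes on $B$, so Proposition 5.1 gives $4\deg B<\deg(Z\cdot G)=5d\le80$. Then (G5) applies.

Summing over $W$ gives $m\le4$, contrary to (5).

### Case 2: a line $L\ni x$ lies in $B$

The multiplicities of $M$ and $Z$ along $L$ are then $\mu$ and $m$. By (D) we have $r\ge n-2$. So the type is $2^n$, $(2^{n-2},3)$, $(2^{n-3},4)$ or $(2^{n-4},3,3)$.

Let $\mathcal X$ be the blow-up of $L\times X$ along the graph of $L\hookrightarrow X$, with exceptional divisor $\mathcal E$. Let $H_L,H_X$ be the two hyperplane classes. The class $\sigma=H_L+H_X-\mathcal E$ is free, since it defines the map to the Grassmannian of lines. Let $\delta_i$ be the degree of the equation $f$ from which $g_i$ comes, and put
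$$\mathcal L_i=(\delta_i-2)H_L+a_i\sigma-\mathcal E .$$

We construct sections of $\mathcal L_i$. Write $f(p+v)=\sum_j f^{(j)}(p,v)$, with $f^{(j)}$ of degree $j$ in $v$. For a linear form $\xi$ and $(p,y)\in L\times X$, consider
$$\xi(p)^{a_i-2}\sum_{j=1}^{a_i}\xi(y)^{a_i-j}f^{(j)}\big(p,\ \xi(p)y-\xi(y)p\big).$$
This is regular; for $a_i=1$ it equals $f^{(1)}(p,y)$. It has bidegree $(\delta_i+a_i-2,a_i)$. Over a point $p$ with $\xi(p)\ne0$, it is the truncation $g_i$ at $p$. Hence it is a section of $\mathcal L_i$.

In our four types, $\mathcal L_i-\mathcal L_l$ is free for $l\le i$. So the base locus of $|\mathcal L_i|$ has codimension at least $i$ for $i\le n-1$. By (G4), the base locus of $|\mathcal L_n|$ contains no surface except possibly the strict transform of $L\times L$, on which $\sigma$ is trivial. Consequently
$$\Psi=\sigma\cdot\prod_{i=3}^n\frac{\mathcal L_i}{a_i+1}$$
is nonnegative on every effective cycle of codimension two in $\mathcal X$.

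Write $\mathcal L_i/(a_i+1)=b_iH_L+h_iH_X-\mathcal E$, and put
$$S=\sum_{i\ge3}(b_i+h_i),\qquad\Theta=\sum_{i\ge3}b_i/h_i-S.$$
On the projective bundle $\mathcal E\to L$, let $\zeta=-\mathcal E|_{\mathcal E}$ and let $\phi$ be a fibre. The normal bundle of the graph is $T_X|_L$, so $\zeta^n=-1$ and $\zeta^{n-1}\phi=1$. Since $d\prod_{i\ge3}h_i=4$, we obtain
$$(H_X-\mu\mathcal E)^2\cdot\Psi=4(1+S+\Theta)-\mu^2(1+S)-2\mu.$$

The self-intersection of the strict transform of $L\times M$ is the sum of the strict transform of $L\times Z$ and an effective divisor on $\mathcal E$. This divisor has class $(m-\mu^2)\zeta+c\phi$, where $c\ge-(m-\mu^2)$ by (G4). Its intersection with $\Psi$ is $(m-\mu^2)(1+S)+c\ge(m-\mu^2)S$. Therefore
$$(m-4)S+\mu^2+2\mu\le4+4\Theta.$$
Put $u=2-\mu$. By (5), the left side exceeds $(S+1)u^2-6u+8\ge8-9/(S+1)$. Hence
$$(S+1)(1-\Theta)<9/4.\tag{6}$$

The contributions of an index $i\ge3$ are as follows.

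| $(\delta_i,a_i)$ | $(2,1)$ | $(3,1)$ | $(3,2)$ | $(4,1)$ | $(4,2)$ | $(4,3)$ |
|---|---|---|---|---|---|---|
| to $S$ | $1$ | $3/2$ | $5/3$ | $2$ | $2$ | $2$ |
| to $\Theta$ | $0$ | $1/2$ | $-1/6$ | $1$ | $0$ | $-1/3$ |

For $2^n$, $(2,4)$ and $(3,3)$ we have $S\ge2$ and $\Theta\le0$. For $(2^{n-2},3)$ and $(2,3,3)$ we have $S\ge19/6$ and $\Theta\le1/3$. In the other cases $S\ge6$ and $\Theta=2/3$. Each possibility contradicts (6).

## 7. Centres of higher codimension

All non-canonical centres now have codimension at least four. Let $x$ be a general point of one, and from now on put $m=\operatorname{mult}_xZ$.

### A local inequality

**Lemma 7.1.** *Let $w$ be a divisorial valuation centred at a smooth threefold point $x\in Y$, scaled so that $w(\mathfrak m)=1$, and put $A=A(w)$. If $f_1,f_2,f_3$ have an isolated common zero at $x$, then*
$$(f_1\cdot f_2\cdot f_3)_x\ge\frac{4\,w(f_1)w(f_2)w(f_3)}{(A-1)^2}.$$

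*Proof.* Let $\mathfrak a_s=\{f:w(f)\ge s\}$. Choose a coordinate $z$ with $w(z)=1$, and let $S=\{z=0\}$. Inversion of adjunction gives $\operatorname{lct}(\mathfrak a_s|_S)\le(A-1)/s$. By (C), the ideal $\mathfrak a_s|_S$ has colength at least $2s^2/(A-1)^2$.

Since $(\mathfrak a_s:z)=\mathfrak a_{s-1}$, summation shows that $\mathfrak a_s$ has colength at least $2s^3/(3(A-1)^2)$ for positive integers $s$. Replace the $f_i$ by powers having a common integral value $s$. Then $(f_1,f_2,f_3)^j\subset\mathfrak a_{js}$. Compare colengths and let $j\to\infty$. ∎

Let $Y$ be a general threefold linear section through $x$. By (E) and Bertini's theorem, $(Y,M|_Y)$ is not lc at $x$, and is klt in a punctured neighbourhood of $x$.

A log resolution of $M$ and $\mathfrak m$ restricts to a log resolution over $Y$. So one of its divisors over $x$, with valuation $v$, induces a valuation $w$ on $Y$ satisfying
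$$w(M)=v(M)>A:=A_Y(w)=A_X(v)-(n-3).$$
Here we scale so that $v(\mathfrak m)=w(\mathfrak m)=1$. In particular $A\ge3$.

Choose $\lambda<2$ with $\lambda v(M)>2A$ and $\lambda\operatorname{mult}_xM>2$. The divisor $G$ of Proposition 5.1 satisfies
$$v(G)>\lambda v(M)+n+t-A_X(v)>A+t+3,\qquad\operatorname{mult}_xG>t+2.$$
Put $m'=\operatorname{mult}_x(Z\cdot G)/(n+1)$ and $\alpha(A)=4A^2/(A-1)^2$. We may take $Y$ general with respect to $G$. Lemma 7.1 then gives
$$m>\alpha(A),\qquad m'>\alpha(A)\,\frac{A+t+3}{n+1}.\tag{7}$$
The derivative of $\alpha(A)(A+c)$ has the sign of $A^2-3A-2c$. In particular,
$$\alpha(A)(A+5)\ge\frac{125}2,\qquad\alpha(A)(A+14)\ge\frac{343}3.\tag{8}$$

### All types except $2^4,2^5,2^6,2^7$ and $(2^3,3)$

Let $n=4$. Clearly $m'\le d$. For type $(2,2,3)$, (7) and (8) give $m'>25/2>d$. For $r=2$, since $A+3\ge\frac34(A+5)$, they give $m'>75/8>d$. Both are contradictions.

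Let $n\ge5$, so that $r\ge3$ and $t\ge2$. For $8<\kappa\le\omega/\varepsilon$, inequalities (2) and (4) give
$$m\le\frac4{1-4/\kappa},\qquad\text{and, if }n\ge6,\quad m'\le\frac8{1-8/\kappa}.\tag{9}$$
We make two adjustments.

- For $n=5$ and $r=3$ we have $\omega\ge72$. Then (2) and Lemma 3.2(c) give $m'\le72/7$.
- For type $(2^4,3)$, the first inequality in (9) holds with $\kappa=24$, by (G3), Lemma 3.2(b), (2) and (3). Also $m'\le12$ by (1).

The first inequalities of (7) and (9) give
$$\frac4\kappa>\frac{2A-1}{A^2}\ge\frac2{A+1},$$
so $A>\kappa/2-1$. The lower bound for $m'$ in (7) is increasing in the ranges below, and every row is a contradiction.

| Case | $\kappa$ | $A>$ | $t\ge$ | $m'>$ | $m'\le$ |
|---|---|---|---|---|---|
| $n=5,\ r=3$ | 18 | 8 | 2 | 11.3 | 72/7 |
| $(2^4,3)$ | 24 | 11 | 4 | 12.4 | 12 |
| $n=6,\ r\le4$ | 28 | 13 | 2 | 12 | 56/5 |
| $n=7,\ r\le6$ | 32 | 15 | 2 | 11.4 | 32/3 |
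| $n=8$ | 36 | 17 | 2 | 11 | 72/7 |

For $n\ge9$ we have $\omega/\varepsilon\ge2^{(2n-2)/3}\ge5n-5\ge40$. Taking $\kappa=5n-5$ gives $m'\le10$. But (7) gives
$$(n+1)m'>\alpha(A)(A+5)>4(A+7)>10n+14,$$
again a contradiction.

### The types $2^6$ and $2^7$

The following notation is also used in §8. Let $W\ni x$ be a component of $Z$. Take a resolution $\widehat W$ on which $\mathfrak m$ and the base ideals of the linear systems under consideration become invertible. Let $K_\nu$ be its prime divisors over $x$, with valuations $\nu$. The class $H_1=H-\sum\nu(\mathfrak m)K_\nu$ is free. For an effective divisor $D\not\supset W$,
$$\sum_\nu\nu(\mathfrak m)H_1^{n-3}K_\nu=\operatorname{mult}_xW,\qquad\sum_\nu\nu(D)H_1^{n-3}K_\nu=\operatorname{mult}_x(W\cdot D).$$

Assume the type is $2^n$, and let $H_T$ be the free part on $\widehat W$ of the tangent system $T$. A general member of $|H-E|$ misses $B_n$. Therefore
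$$H_1H_T^{n-3}=\deg W-2^{n-3}\operatorname{mult}_xW.$$
If $D\sim_{\mathbb Q}H$, the class $H_1-\sum(\nu(D)-\nu(\mathfrak m))K_\nu$ is effective. Hence
$$\deg W\ge2^{n-3}\operatorname{mult}_xW+\sum_\nu\big(\nu(D)-\nu(\mathfrak m)\big)H_T^{n-3}K_\nu.\tag{10}$$

Suppose $K_\nu$ maps with degree $f$ onto an $(n-3)$-dimensional subvariety $K\subset E$. Then $H_1^{n-3}K_\nu=f\deg K$ and $H_T^{n-3}K_\nu=f\,\delta(K)$, where
$$\delta(K)=2^{n-3}\deg K-e(F_0;K).$$
By (G2) and Lemma 3.2(b) for $n=5,6$, and by (4) for $n=7$,
$$\delta(K)/\deg K\ \ge\ 1,\ 4,\ 10\quad\text{for }n=5,\ 6,\ 7\text{ respectively}.\tag{11}$$

Take $D=G/(n+1)$. Since $t=n-2$, we have $\operatorname{mult}_xD\ge1$, so all terms in (10) are nonnegative. Sum over the components of $Z$, and use (7) and (8). For $n=6$ and $n=7$ respectively, this gives
$$64\ge8m+4(m'-m)>\tfrac47\alpha(A)(A+14)\ge\tfrac{196}3,$$
$$128\ge16m+10(m'-m)>\alpha(A)\big(16+\tfrac54A\big)\ge\tfrac87\alpha(A)(A+14)\ge\tfrac{392}3.$$
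Both are contradictions.

## 8. The types $2^4$, $2^5$ and $(2^3,3)$

### A second local inequality

Let $z,u_1,u_2$ be coordinates on a smooth threefold germ with a mobile boundary $M$. For a branch $C$ of $M^2$, put $\operatorname{ord}_Cu=\min_i\operatorname{ord}_Cu_i$. Summing over the branches with their coefficients, define
$$I(s)=\sum_C\min(s\operatorname{ord}_Cz,\ \operatorname{ord}_Cu).$$

**Lemma 8.1.** *Work over an algebraically closed field of characteristic zero. Let $(Y,x)$ be a smooth threefold germ such that $(Y,M)$ is klt outside $x$. Let $w$ be a divisorial valuation with $w(M)>A(w)$, and let $z$ be a coordinate with $w(z)=w(\mathfrak m)=1$. Then there are coordinates $z,u_1,u_2$ and a number $b\ge1$ with $I(b)>4b+4$.*

*Proof.* Choose $u_1,u_2$ to maximize $b=\min_i w(u_i)$. This is possible because the values of $w$ are discrete and $A(w)\ge1+2b$. Write $b=p/q$ in lowest terms.

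Let $Y'\to Y$ be the blow-up with weights $(q,p,p)$. Let $R$ be its exceptional divisor, $\mu=\operatorname{ord}_RM$, and $M'$ the strict transform of $M$. The crepant boundary on $Y'$ is $M'+(\mu-2p-q+1)R$.

Write $(M')^2=Z'+Z_R$, where $Z'$ is the strict transform of $M^2$ and $Z_R$ is supported on $R$. Since $R^3=1/(qp^2)$,
$$I(b)=p\,Z'\cdot R=\frac{\mu^2}{pq}+p\,(-R)\cdot Z_R.\tag{12}$$
If $\mu\ge2p+q$, we are done. So assume $\mu<2p+q$.

We claim that the crepant pair is not lc along some curve $\Gamma\subset R$ other than $\{z=0\}$. The centre of $w$ meets the chart $z\ne0$ and is not the origin of that chart. So the claim holds unless this centre is a smooth point $y$ of $Y'$. In that case $q\ge2$, since otherwise subtracting multiples of $z^b$ from the $u_i$ would increase $b$.

Choose a rational $c<1$ with $c\,w(M)>A(w)$. On a log resolution $\tau:Y''\to Y'$, write the pullback of $K_Y+cM$ as $K_{Y''}+\Delta+cM''$, with $M''$ free. Let $N=\lfloor\Delta^{\ge1}\rfloor$. Every component of $N$ lies over $x$ and has negative log discrepancy for $(Y,M)$. It suffices to show that $y$ is not isolated in $\tau(N)$.

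Suppose it is, and let $N_0$ be the part of $N$ over $y$. Put $D=\lceil-\Delta-\tau^*R\rceil$. Since $cM''-\tau^*R$ is nef over $Y$, relative Kawamata–Viehweg vanishing shows that sections of $\mathcal O_{N_0}(D+N_0)$ lift to $\mathcal O(D+N_0)$ over a neighbourhood of $x$.

A local equation $s$ of $R$ at $y$ gives such a section, and it generates the sheaf at the generic points of $N_0$. The positive part of $D+N_0$ is exceptional over $Y$. So the lift is a function $f\in\mathcal O_{Y,x}$ with the same order as $s$ along each component of $N_0$. This is impossible, because $\mathfrak m\mathcal O_{Y',y}=(s^q)$ and $q\ge2$. The claim follows.

By (B), the curve $\Gamma$ has coefficient greater than $4(2p+q-\mu)$ in $Z_R$. Its equation has weighted degree at least $p$, so $-R\cdot\Gamma\ge1/(pq)$. Now (12) gives
$$I(b)>\frac{\mu^2+4p(2p+q-\mu)}{pq}\ge4b+4.\qquad∎$$

### An arc of high contact

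For our three types, (1) gives $m\le8$, and $m\le6$ for $(2^3,3)$.

Choose general linear local coordinates $z=z_1,z_2,\dots,z_n$ at $x$. Let $\Bbbk$ be the algebraic closure of $\mathbb C(\tau)=\mathbb C(\tau_2,\dots,\tau_{n-2})$. Take the generic threefold section
$$Y=\{z_i=\tau_iz:\ 2\le i\le n-2\}\subset X_\Bbbk .$$
The projection $(z_1:\dots:z_{n-2})$ is finite on the projectivized tangent cone of $Z$. It follows that $Y$ computes the multiplicity at $x$ of every codimension-three cycle over $\mathbb C$ supported in $Z$.

Apply Lemma 8.1, and let $\gamma$ be the arc $u_1=u_2=0$, with parameter $z$. The function $I$ is concave and nondecreasing, with $I(0)=0$ and $I(1)=m$.

Say that a branch $C$ has *mass* $\operatorname{ord}_Cz$, and has *contact $>j$* if $\operatorname{ord}_Cu>j\operatorname{ord}_Cz$. The right derivative $I'(j)$ is the total mass of the branches of contact $>j$. Lemma 8.1 and concavity give the implication
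$$I(s)\le4s+4\text{ on }[1,j]\quad\Longrightarrow\quad I'(j)>4\ \text{ and }\ I(j+1)>4(j+1).\tag{13}$$

Apply this with $j=1$. The tangent direction of $\gamma$ is the generic point of a component $P$ of the projectivized tangent cone of $Z$, with coefficient $m_P=I'(1)>4$. Since $m\le8$, the variety $P$ is a linear space $\mathbb P^{n-3}\subset E$.

**Claim.** *For the types $2^4$ and $2^5$ we have $I(1)+I(2)\le16$.*

Let $T'\subset T$ consist of the tangent forms whose quadratic part on $X$ vanishes on $P$.

Suppose first that $\dim T/T'\ge2$ for $n=4$, or $\dim T/T'\ge4$ for $n=5$. Then $\delta(P)\ge2^{n-4}$; for $n=5$, note that four independent conics map the plane onto a nondegenerate surface. Apply (10) with a general $D\in T$ and sum over $Z$. This gives
$$16\ge2m+m_P\ge I(1)+I(2).$$

Otherwise $\dim T'\ge3$ for $n=4$, and $\dim T'\ge2$ for $n=5$. On $Y$, the members of $T'$ lie in $\mathfrak m\cdot(u_1,u_2,z^2)$. Let $I_W$ denote the function $I$ for a component $W$ of $Z$. If some $D\in T'$ does not contain $W$, then (1) gives
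$$I_W(1)+I_W(2)\le\operatorname{mult}_x(W\cdot D)\le16\deg W/d.$$

If every member of $T'$ contains $W$, then $n=5$ and $W$ is the linear section defined by the pencil $T'$. Its two quadratic parts have no common factor, since otherwise $F_0$ would have length at least $8$. Hence $\operatorname{mult}_xW=4$ and $I_W(1)+I_W(2)\le12$. Summing over $W$ proves the Claim.

By concavity, the Claim gives $I(s)\le16s/(s+1)$ on $[1,2]$ and $I(s)\le16s/3$ on $[2,3]$. Both bounds are at most $4s+4$. For $(2^3,3)$ we have $I(s)\le6s$. Thus (13) applies with
$$j=3\ \text{ for }2^4\text{ and }2^5,\qquad j=2\ \text{ for }(2^3,3).$$

The $j$-jet of $\gamma$ is defined over $\mathbb C(\tau)=\mathbb C(P)$. Otherwise a Galois conjugate would give a second, disjoint set of branches of mass greater than $4$, contrary to $m\le8$.

### The final contradiction

Let $V_i$ be the space of complex linear forms vanishing to order at least $i$ along $\gamma$. Then $V_2\supset T$ and $\dim V_2=r+2$. Moreover,
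$$\dim V_{j+1}\le2.\tag{14}$$
Indeed, otherwise a general $D\in V_{j+1}$ contains no component of $Z$. Then $\operatorname{mult}_x(Z\cdot D)\ge I(j+1)>4(j+1)$, contrary to (1).

For $2\le i\le j$, put $\rho_i=\dim V_i/V_{i+1}$. Taking the coefficient of $z^i$ embeds $V_i/V_{i+1}$ in $\mathbb C(P)$. If $\rho_i\ge1$, this defines a nondegenerate rational map $\psi_i:P\dashrightarrow\mathbb P^{\rho_i-1}$.

By (13), there is a component $W$ of $Z$ whose branches of contact $>j$ have total mass
$$\beta>4\deg W/d,\qquad\beta\in\mathbb Z.\tag{15}$$
The branches of $W\cap Y$ correspond to the points of the divisors $K_\nu\subset\widehat W$ over the geometric generic point of $\mathbb P^{n-3}$. The branches of contact $>j$ form a Galois-stable set. Let $K^*=\sum\nu(\mathfrak m)K_\nu$, summed over the corresponding divisors. Then $K^*$ has degree $\beta$ over $P$.

For these $\nu$ and for $i\le j$, we have $\nu(V_i)\ge i\,\nu(\mathfrak m)$. For $l\in V_i$, the residue of $l/z^i$ on $K_\nu$ is its coefficient along $\gamma$.

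Let $2\le i,k\le j$, with $\rho_i\ge1$ and $V_k|_W\ne0$. Let $H_i$ be the free part of $V_i$ on $\widehat W$. The preceding observations show that $H_i$ induces $\psi_i$ on $K^*$, and that the classes
$$H-H_i-iK^*\qquad\text{and}\qquad H_1-(k-1)K^*$$
are effective.

**Type $2^4$.** On the surface $\widehat W$ we obtain
$$\deg W=HH_1\ge iK^*H_1+(k-1)K^*H_i\ge\big(i+(k-1)(\rho_i-1)\big)\beta.$$
By (14), $\rho_2+\rho_3\ge4$. Take $(i,k)=(2,2)$ if $\rho_2\ge3$. Take $(2,3)$ if $\rho_2=2$, noting that then $\dim V_3=4$. Take $(3,2)$ if $\rho_2\le1$. In each case $\deg W\ge4\beta$, contrary to (15).

**The two fivefolds.** Let $\psi_2$ be given by forms of degree $h$ without common factor on the plane $P$. Its system contains $T|_P$, which consists of conics with finite base locus. Hence $h\ge2$.

Let $\theta_i$ be the intersection number of $\psi_2^*\mathcal O(1)$ and $\psi_i^*\mathcal O(1)$ on a resolution of these maps. Then
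$$\deg W\ge HH_1H_2\ge iK^*H_1H_2+(k-1)K^*H_iH_2=\big(ih+(k-1)\theta_i\big)\beta.\tag{16}$$

For type $(2^3,3)$, (14) gives $\rho_2\ge4$. Either $h\ge3$, or $\psi_2$ is given by at least four independent conics and $\theta_2\ge2$. With $i=k=2$, (16) gives $\deg W\ge6\beta$, contrary to (15).

For type $2^5$, the map $\psi_2$ is generically finite by (11). So $\theta_2\ge\rho_2-2$, and $\theta_3\ge1$ whenever $\rho_3\ge2$. Also $\dim V_3=7-\rho_2$, and $\rho_2+\rho_3\ge5$ by (14). We apply (16) as follows.

- If $\rho_2\ge6$, take $(i,k)=(2,2)$.
- If $\rho_2\in\{4,5\}$ and $V_3|_W\ne0$, take $(i,k)=(2,3)$.
- If $\rho_2\le3$, take $(i,k)=(3,3)$.

Each choice gives $\deg W\ge8\beta$, contrary to (15).

The only remaining possibility is that $\rho_2=5$ and $W$ is the linear section defined by the pencil $V_3$. Then $\deg W=32$, and $\beta\ge5$ by (15). Taking $i=k=2$ gives $32\ge7\beta\ge35$, a contradiction.

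Thus $(X,M)$ is canonical for every mobile boundary $M\sim_{\mathbb Q}H$. By (A), the Theorem follows. ∎

## References

[Br] J. Briançon, *Description de $\mathrm{Hilb}^n\mathbb C\{x,y\}$*, Invent. Math. 41 (1977).

[Ch] I. Cheltsov, *Non-rationality of the 4-dimensional smooth complete intersection of a quadric and a quartic not containing planes*, Sb. Math. 194 (2003).

[Co] A. Corti, *Singularities of linear systems and 3-fold birational geometry*, in LMS Lecture Note Ser. 281 (2000).

[De] P. Deligne, *Le théorème de Noether*, SGA 7 II, Exposé XIX.

[dF] T. de Fernex, *Birationally rigid hypersurfaces*, Invent. Math. 192 (2013); erratum, 203 (2016).

[dFEM] T. de Fernex, L. Ein, M. Mustață, *Multiplicities and log canonical threshold*, J. Algebraic Geom. 13 (2004).

[DM] O. Debarre, L. Manivel, *Sur la variété des espaces linéaires contenus dans une intersection complète*, Math. Ann. 312 (1998).

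[EP] D. Evans, A. Pukhlikov, *Birationally rigid complete intersections of high codimension*, Izv. Math. 83 (2019).

[IM] V. Iskovskikh, Yu. Manin, *Three-dimensional quartics and counterexamples to the Lüroth problem*, Mat. Sb. 86 (1971).

[La] R. Lazarsfeld, *Positivity in Algebraic Geometry II*, Springer, 2004.

[P1] A. Pukhlikov, *Birationally rigid Fano complete intersections*, J. reine angew. Math. 541 (2001).

[P2] A. Pukhlikov, *Birationally rigid Fano complete intersections. II*, arXiv:1110.2052.

[P3] A. Pukhlikov, *Birationally rigid complete intersections of quadrics and cubics*, Izv. Math. 77 (2013).

[P4] A. Pukhlikov, *Birational geometry of algebraic varieties with a pencil of Fano complete intersections*, Manuscripta Math. 121 (2006).

[P5] A. Pukhlikov, *On the multiplicity of solutions of a system of algebraic equations*, arXiv:1205.1995.

[P6] A. Pukhlikov, *Birational geometry of Fano double spaces of index two*, Izv. Math. 74 (2010).

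[Zh] Z. Zhuang, *Birational superrigidity and K-stability of Fano complete intersections of index one* (with an appendix written jointly with C. Stibitz), arXiv:1802.08389.
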